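\documentclass[a4paper,10pt]{article}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{tm}{Theorem}
\newtheorem{lm}[tm]{Lemma}
\newtheorem{pr}[tm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[tm]{Definition}
\theoremstyle{remark}
\newtheorem{rk}[tm]{Remark}

\newcommand{\dd}{\mathrm{d}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\one}{\mathbf{1}}

\numberwithin{tm}{section}
\numberwithin{equation}{section}

\begin{document}
\title{On self-similar condensation in weak turbulence theory for the nonlinear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We describe the onset of condensation for the isotropic weak turbulence equation of the three-dimensional cubic Schr\"odinger equation, for spectra that are thermal at low frequencies and depleted at high ones. If $\omega f(0,\omega)$ is nonincreasing and tends to $T_0$ at the origin, then the solution blows up exactly at time $t_*=6/(\pi^2T_0^2)$. In this class, self-similar blow-up profiles with tail $\omega^{-\nu}$ exist if and only if $1<\nu\leq\nu_*$, where $\nu_*\approx1.05$ is given by an explicit formula. Truncated Rayleigh-Jeans spectra select the anomalous exponent $\nu_*$, and for $\nu$ close to one the profiles attract solutions with finite mass and energy. We also find the growth exponent of the condensate, both after blow-up and in the long time limit with infinite mass.
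\end{abstract}

\section{Introduction}
In weak turbulence theory, the spectrum of a weakly nonlinear wave system evolves according to a kinetic equation. For the cubic Schr\"odinger equation in three dimensions, and for spectra $f(t,\omega)$ that depend only on $\omega=|k|^2$, this equation is (cf.~\cite{DNPZ92}, \cite{EV15})
\begin{equation}\label{wte}
\partial_tf_1=\frac12\iint_{[0,\infty)^2}\frac{\min_i\sqrt{\omega_i}}{\sqrt{\omega_1}}\big[(f_1+f_2)f_3f_4-(f_3+f_4)f_1f_2\big]\dd\omega_3\dd\omega_4,
\end{equation}
with $f_i=f(t,\omega_i)$ and $\omega_2=(\omega_3+\omega_4-\omega_1)_+$. The mass and the energy are the zeroth and first moments of $g=\sqrt\omega f$.

Solutions to \eqref{wte} can blow up in finite time, and $g$ can develop a Dirac mass $M(t)\delta_0$, called the condensate \cite{EV15}. The proofs of these facts give neither the exact blow-up time nor the form of the singularity. Formal and numerical studies (cf.~\cite{S91}, \cite{ST95}, \cite{LLPR01}, \cite{S10}) predict that
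\begin{equation}\label{ansatz}
f(t,\omega)\approx\ell(t)^{-\nu}\Phi\big(\omega/\ell(t)\big),\qquad\ell(t)=(1-t/t_*)^{\frac1{2(\nu-1)}},
\end{equation}
that the spectrum at time $t_*$ behaves like $\omega^{-\nu}$, and that afterwards
\begin{equation}\label{gamma}
M(t)\approx(t-t_*)^{\gamma(\nu)},\qquad\gamma(\nu)=\frac{3-2\nu}{4(\nu-1)}.
\end{equation}
The exponent $\nu$ is anomalous, in that dimensional analysis does not determine it. We know of no solution to \eqref{wte} for which this picture has been proved. See \cite{BV14} for bounds near blow-up, and \cite{EV26} for a recent account.

Kierkels and Vel\'azquez \cite{KV15,KV16} constructed self-similar solutions to a quadratic approximation of \eqref{wte}, which is meant to apply once the condensate carries most of the mass. They point out in \cite{KV16} that this approximation fails if $g\approx\omega^{-\rho}$ with $\frac12<\rho<1$. For such tails they suggest that $M\sim t^\alpha$ with $\alpha\leq\frac{1-\rho}{2\rho-1}$, and they leave the value of $\alpha$ open. With $\rho=\nu-\frac12$, this is also the regime of \eqref{gamma}.\\

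In this paper we establish self-similar blow-up, exponent selection and the law \eqref{gamma} for the full equation \eqref{wte}, in the class of data for which $\omega f$ is bounded and nonincreasing. The basic example is the Rayleigh-Jeans spectrum $T_0/\omega$ with its high frequencies removed, as in evaporative cooling. Escobedo and Menegaki \cite{EM24} showed that this datum condenses in finite time. We compute the time and the anomalous exponent. The same time governs truncations of the bounded equilibria $T_0/(\omega+\varepsilon)$ as $\varepsilon\to0$, although these equilibria are stable under suitable small perturbations \cite{EM26}. We also show that $\alpha=\frac{1-\rho}{2\rho-1}$.

The proofs rest on three facts. First, the truncation makes the temperature at low frequencies grow according to $\dot T=\frac{\pi^2}{12}T^3$. Second, the flow preserves the monotonicity of $\omega f$. As a function of $\log\omega$, the ratio $\omega f/T$ is then a front which invades an unstable state. Third, the positivity of the collision kernel on convex test functions (cf.~\cite{L13}, \cite{EV15}) bounds the motion of this front by that of its linearisation. The front therefore moves at the linear speed of Kolmogorov, Petrovsky and Piskunov \cite{KPP37}, and this speed fixes $\nu$. Our oscillating subsolutions follow \cite{AW78} and \cite{D79}. Fronts without a comparison principle were treated in a similar spirit in \cite{BNPR09} and \cite{HR14}.

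Our profiles behave like $1/\omega$ near zero. We do not construct the bounded profile with $\nu\approx1.23$ that is observed numerically for bounded data, and that problem remains open. Also, we prove convergence to the profile only for $\nu$ close to one. For $\nu=\nu_*$ we identify the exponents.

Section \ref{sec:results} contains the definitions and results. In Section \ref{sec:operator} we study the collision operator, and in Section \ref{sec:fronts} the motion of fronts. The profiles are constructed in Section \ref{sec:profiles}. Sections \ref{sec:condensate} and \ref{sec:asymptotics} treat the condensate and the asymptotics near blow-up.

\section{Notation and results}\label{sec:results}
We write $\Delta_y^2\varphi(z)=\varphi(z+y)+\varphi(z-y)-2\varphi(z)$, $a\wedge b=\min\{a,b\}$ and $a\vee b=\max\{a,b\}$. By $A\asymp B$ we mean that $A/B$ lies between positive constants.

\begin{df}\label{df:weak}
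For $0\leq x\leq y\leq z$ and $w=(x+y-z)_+$, let
\[
\cK_\varphi(x,y,z)=\frac{\Delta^2_{y-x}\varphi(z)}{\sqrt{yz}}+\sqrt{\frac{w}{xyz}}\,\big(\varphi(w)+\varphi(z)-\varphi(x)-\varphi(y)\big),
\]
where the first term is zero if $y=0$, and the second if $w=0$. We extend $\cK_\varphi$ symmetrically. Let $g(t)$ be a vaguely continuous family of nonnegative Radon measures on $[0,\infty)$, and write $m(t,r)=g(t,[0,r])$ and $M(t)=m(t,0)$. We call $g$ a {\em weak solution} if for some $\rho\in(\frac12,1)$ we have, locally uniformly in $t$,
\begin{equation}\label{growth}
m(t,r)\leq C(1+r)^{1-\rho},
\end{equation}
and if for all $\varphi\in C_c^2([0,\infty))$ we have, in time-integrated form,
\begin{equation}\label{weak}
\frac{\dd}{\dd t}\int\varphi\,\dd g=\frac16\iiint\cK_\varphi\,\dd g\,\dd g\,\dd g.
\end{equation}
\end{df}
This is the symmetrised form of the weak formulation with interacting condensate in \cite{EV15}. Note that $\cK_\varphi\geq0$ if $\varphi$ is convex.

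\begin{df}
For $0<p<x$ let
\begin{multline*}
q_p[f](x)=\frac12\iint_{\{y,\,z,\,y+z-x>p\}}f(y)f(z)f(y+z-x)\dd y\dd z\\
-\frac{f(x)}2\iint_{\{y,z>p\}}\big(\one_{\{y+z<x+p\}}+\one_{\{|y-z|<x-p\}}\big)f(y)f(z)\dd y\dd z,
\end{multline*}
and, keeping the two terms apart,
\[
Q[f](x)=\frac1{\sqrt x}\int_0^xq_p[f](x)\,\dd\sqrt p=\Gamma[f](x)-\Lambda[f](x)f(x).
\]
By a {\em solution} we mean a nonnegative solution to $\partial_tf=Q[f]$ that is $C^1$ in time with respect to the norm $\sup_\omega|\omega f|$. A {\em continuation} of $f$ is a weak solution on $[0,\infty)$ with bounded mass that equals $\sqrt\omega f$ as long as $f$ exists.
\end{df}

\begin{rk}\label{rk:same}
If $\omega f$ is bounded and $\int_1^\infty f\dd\omega<\infty$, then $Q[f]$ is the right hand side of \eqref{wte}. Indeed, the four products in \eqref{wte} are then separately integrable, and it suffices to write $\min_i\sqrt{\omega_i}=\int_0^\infty\one_{\{\min_i\omega_i>p\}}\dd\sqrt p$ and to cancel the common parts of the terms containing $f_1$. This covers our profiles and all solutions with finite mass. It does not cover $f=1/\omega$, which only serves as a comparison function. For the existence of global weak solutions with finite mass and energy we refer to \cite{EV15}.
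\end{rk}

\begin{df}\label{df:sigma}
Let $\cM$ be the set of right-continuous nonincreasing functions $\theta:(0,\infty)\to[0,1]$. We set
\[
c_0=\frac{\pi^2}{12},\qquad t_*=\frac6{\pi^2},\qquad T(t)=(1-t/t_*)^{-1/2},
\]
and, for $0<s<1$ and $0\leq\lambda<1$,
\begin{align*}
k(s)&=\frac{2s^{3/2}\log(1/s)}{1-s^2}+\frac{2\arcsin\sqrt s}{\sqrt{1-s}}-\frac{2\operatorname{arsinh}\sqrt s}{\sqrt{1+s}},\\
\sigma(\lambda)&=\frac{\pi^2}6+\int_0^1k(s)\big[s^\lambda-1+s^{-3/2}(s^{-\lambda}-1)\big]\dd s.
\end{align*}
Lastly,
\[
v_*=\min_{0<\lambda<1}\frac{\sigma(\lambda)}\lambda=\frac{\sigma(\lambda_*)}{\lambda_*},\qquad\nu_*=1+\frac{c_0}{v_*}.
\]
\end{df}

\begin{rk}\label{rk:nu}
We have $k(s)\geq2s^{3/2}\log(1/s)$, and $k(s)=O(s^{3/2}\log(1/s))$ as $s\to0$. So $\sigma$ is strictly convex and tends to infinity as $\lambda\to1$. Thus $\lambda_*$ is unique, and $\sigma(\lambda)/\lambda$ decreases strictly from $\infty$ to $v_*$ on $(0,\lambda_*]$. From $s^{\pm\lambda}-1\geq\pm\lambda\log s$ we get
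\[
\sigma(\lambda)\geq2c_0+2\lambda\int_0^1(1-s^{3/2})\log^2s\,\dd s=2c_0+\tfrac{468}{125}\lambda>6c_0\lambda.
\]
Hence $v_*>6c_0$, and $1<\nu_*<\frac76$. A numerical evaluation, which the proofs do not use, gives $\lambda_*\approx0.28$, $v_*\approx16$ and $\nu_*\approx1.05$.
\end{rk}

\subsection{Statement of main results}
We normalise $T_0=1$. The general case follows from the symmetry $f\mapsto T_0f(T_0^2t,\omega)$.

\begin{tm}[Blow-up time]\label{tm:time}
Let $\theta_0\in\cM$ with $\theta_0(0^+)=1$. There is a unique maximal solution with $f(0,\omega)=\theta_0(\omega)/\omega$, and it is defined exactly on $[0,t_*)$. The function $\omega f(t,\omega)$ is nonincreasing in $\omega$, and tends to $T(t)$ as $\omega\to0$. If the initial mass is finite, then $\sqrt\omega f$ is a weak solution with constant mass.
\end{tm}

\begin{tm}[Self-similar profiles]\label{tm:profiles}
Given $\nu>1$, the equation
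\begin{equation}\label{profile}
\frac{c_0}{\nu-1}\big(\xi\Phi'(\xi)+\nu\Phi(\xi)\big)=Q[\Phi](\xi)
\end{equation}
has a solution $\Phi\in C^1((0,\infty))$ for which $\xi\Phi$ is a nonconstant element of $\cM$ if and only if $\nu\leq\nu_*$. Any such $\Phi$ satisfies $\Phi\sim1/\xi$ as $\xi\to0$, and $\Phi\sim A\xi^{-\nu}$ as $\xi\to\infty$, with $A>0$. The right hand side of \eqref{ansatz} then solves \eqref{wte} for $t<t_*$.
\end{tm}

\begin{tm}[Selection of the exponent]\label{tm:selection}
Let $f$ be as in Theorem \ref{tm:time}, with finite mass, and suppose that $1-\theta_0(\omega)=O(\omega^{\lambda_*})$ as $\omega\to0$. Then $f(t_*,\omega)=\lim_{t\to t_*}f(t,\omega)$ exists for all $\omega>0$, and
\[
f(t_*,\omega)=\omega^{-\nu_*+o(1)}\quad\text{as }\omega\to0.
\]
Every continuation satisfies $M(t_*)=0$, and $M(t_*+t)=t^{\gamma(\nu_*)+o(1)}$ as $t\downarrow0$.
\end{tm}

This applies for instance to $f(0,\omega)=\omega^{-1}\one_{(0,1)}(\omega)$ and to $f(0,\omega)=(e^\omega-1)^{-1}$.

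\begin{tm}[Convergence to self-similarity]\label{tm:convergence}
There is $\lambda_0>0$ with the following property. Given $\lambda\in(0,\lambda_0)$ and $c>0$, let $\nu=1+c_0\lambda/\sigma(\lambda)$. There is a profile $\Phi$ as in Theorem \ref{tm:profiles} such that every $f$ as in Theorem \ref{tm:time} with $1-\theta_0(\omega)\sim c\,\omega^\lambda$ as $\omega\to0$ satisfies
\[
\lim_{t\to t_*}\ \sup_{\xi>0}\ \xi\,\big|\ell(t)^\nu f(t,\ell(t)\xi)-\Phi(\xi)\big|=0,
\]
and $f(t_*,\omega)\sim A\omega^{-\nu}$ as $\omega\to0$. If the mass is finite, then every continuation satisfies $M(t_*+t)\asymp t^{\gamma(\nu)}$ as $t\downarrow0$.
\end{tm}

\begin{tm}[Bounded data]\label{tm:bounded}
Let $\theta_0$ be as in Theorem \ref{tm:selection}, and let $f^\varepsilon$ be the maximal solution with datum $\theta_0(\omega)/(\omega+\varepsilon)$. As $\varepsilon\to0$, the life span of $f^\varepsilon$ tends to $t_*$. So does $\inf\{t:M(t)>0\}$, for any choice of continuations.
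\end{tm}

\begin{tm}[Infinite mass]\label{tm:infinite}
Let $\rho\in(\frac12,1)$, and let $g$ be a weak solution on $[0,\infty)$ that satisfies \eqref{growth} with this $\rho$. If $m(0,r)\asymp r^{1-\rho}$ as $r\to\infty$, and $\liminf_{r\to0}r^{-2}m(0,r)>0$, then $M(t)\asymp t^{\frac{1-\rho}{2\rho-1}}$ as $t\to\infty$.
\end{tm}

\section{The collision operator, and an invariance result}\label{sec:operator}
\subsection{Bounds and linearisation}
The derivative of $Q$ at $f$ in the direction $h$ is
\[
\frac1{2\sqrt x}\int_0^\infty\kappa[f,f](x,z)h(z)\dd z-\Lambda[f](x)h(x),\qquad\kappa=\int_0^{x\wedge z}\kappa_p\,\dd\sqrt p,
\]
where, with $d=|x-z|$,
\begin{multline}\label{kappa}
\kappa_p[F,G](x,z)=\int_p^\infty\big(F(y)G(y+d)+G(y)F(y+d)\big)\dd y\\
+\int_p^{x+z-p}F(y)G(x+z-y)\dd y-F(x)I[G]-G(x)I[F].
\end{multline}
Here $I[F]=\int_{d+p}^{x+z-p}F$ if $z>x$, and $I[F]=\int_p^{d+p}F+\int_p^{x+z-p}F$ if $z<x$.

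Let $f_*(y)=1/y$. For $F=G=f_*$, the two integrals in \eqref{kappa} equal $\frac2d\log\frac{d+p}p$ and $\frac2{x+z}\log\frac{x+z-p}p$. On both sides of the diagonal we obtain
\[
\tfrac12\kappa_p[f_*,f_*](x,z)=\frac zx\left(\frac1d\log\frac{d+p}p-\frac1{x+z}\log\frac{x+z-p}p\right).
\]
If $x\vee z=1$ and $x\wedge z=s$, then integration by parts gives
\begin{equation}\label{logs}
\begin{split}
\int_0^s\log\frac{d+p}p\,\dd\sqrt p&=\sqrt s\log\tfrac1s+2\sqrt{1-s}\,\arcsin\sqrt s,\\
\int_0^s\log\frac{x+z-p}p\,\dd\sqrt p&=\sqrt s\log\tfrac1s+2\sqrt{1+s}\,\operatorname{arsinh}\sqrt s,
\end{split}
\end{equation}
so that
\begin{equation}\label{kstar}
\tfrac12\kappa[f_*,f_*](x,z)=\tfrac zx\,k(s)>0.
\end{equation}

We now set $\cQ[\theta](\omega)=\omega Q[\theta f_*](\omega)$. By homogeneity,
\[
\cQ[\theta](\omega)=\int\theta(z_1\omega)\theta(z_2\omega)\theta(z_3\omega)\,\dd(\Pi_+-\Pi_-)(z),
\]
where the nonnegative measures $\Pi_+$ and $\Pi_-$ come from the gain and loss terms. The measure $\Pi_-$ is carried by $\{z_3=1\}$, and its mass is the constant $\Lambda_*=\Lambda[f_*]$. We define
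\[
Kh(\omega)=\int\textstyle\sum_ih(z_i\omega)\,\dd(\Pi_++\Pi_-)(z).
\]

\begin{lm}\label{lm:K}
The measures $\Pi_\pm$ are finite, and $K\omega^\mu=\hat K(\mu)\omega^\mu$ with $\hat K(\mu)<\infty$ for $-\frac12<\mu<1$. For $0\leq\theta,\tilde\theta\leq1$ we have
\begin{equation}\label{bounds}
|\cQ[\theta]-\cQ[\tilde\theta]|\leq K|\theta-\tilde\theta|,\qquad\omega\Gamma[\theta f_*]\leq K(\theta^3),\qquad\Lambda[\theta f_*]\leq K(\theta^2).
\end{equation}
\end{lm}
\begin{proof}
We have $Kh(1)=\int\kappa^+(z)h(z)\frac{\dd z}z+\Lambda_*h(1)$, where $\kappa^+$ is $\frac12\kappa[f_*,f_*](1,z)$ with the minus signs in \eqref{kappa} reversed. By \eqref{logs}, $\kappa^+$ is $O(\sqrt z\,|\log z|)$ near $0$, $O(|z-1|^{-1/2})$ near $1$, and $O(z^{-1}\log z)$ near infinity. For the last bound we use that $I[f_*]=O(1/z)$. Since $\Lambda_*\leq\int\kappa^+\frac{\dd z}z$, the first claims follow. The first bound in \eqref{bounds} follows by telescoping, and the others from the inequality of arithmetic and geometric means.
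\end{proof}

In particular $\cQ$ is a bounded cubic map on the bounded Borel functions. Thus every nonnegative datum with $\omega f$ bounded has a unique maximal solution, whose sign is preserved because $\Gamma\geq0$. The marginals of $\Pi_\pm$ are absolutely continuous, apart from the atom at $z_3=1$, so $\Gamma[f]$ and $\Lambda[f]$ are continuous on $(0,\infty)$.

\begin{lm}\label{lm:RJ}
For $\varepsilon\geq0$ we have $Q[(\omega+\varepsilon)^{-1}]=c_0(\omega+\varepsilon)^{-1}$.
\end{lm}
\begin{proof}
Let $L=\log(x/p)$. Collecting the boundary terms, we find
\[
\partial_pq_p[f_*](x)=-\frac1p\Big(\frac L{x-p}+\frac L{x+p}\Big)+\frac1x\Big(\frac{2L}p-\frac L{x+p}+\frac L{x-p}\Big)=0.
\]
Letting $p\to x$ therefore gives
\[
q_p[f_*](x)=\frac1{2x}\int_1^\infty\!\!\int_1^\infty\frac{\dd y\dd z}{yz(y+z-1)}=\frac1{2x}\int_1^\infty\frac{\log y\,\dd y}{y(y-1)}=\frac{c_0}x.
\]
It remains to note that $q_p[f_*(\cdot+\varepsilon)](x)=q_{p+\varepsilon}[f_*](x+\varepsilon)$.
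\end{proof}

Since $\dot T=c_0T^3$, the change of variables
\begin{equation}\label{change}
\omega f(t,\omega)=T(t)\,\theta(\tau,\omega),\qquad e^{c_0\tau}=T(t),
\end{equation}
maps $[0,t_*)$ to $[0,\infty)$, and transforms $\partial_tf=Q[f]$ into
\begin{equation}\label{theta}
\partial_\tau\theta=\cQ[\theta]-c_0\theta.
\end{equation}
For the deficit $u=1-\theta$ this reads
\begin{equation}\label{ueq}
\partial_\tau u=\cL u-N[u].
\end{equation}
Here, by \eqref{kstar} and with $u_i=u(z_i\omega)$,
\begin{align*}
\cL u(\omega)&=\int_0^1k(s)\big[u(s\omega)+s^{-3/2}u(\omega/s)\big]\dd s-(\Lambda_*+c_0)u(\omega),\\
N[u](\omega)&=\int(u_1u_2+u_1u_3+u_2u_3-u_1u_2u_3)\,\dd(\Pi_+-\Pi_-).
\end{align*}
As $\cQ$ is cubic, $\cL1=3c_0-c_0$. Hence $\cL\omega^\lambda=\sigma(\lambda)\omega^\lambda$. The semigroup $e^{\tau\cL}$ preserves positivity, and $|N[u]|\leq K(u^2)$ if $0\leq u\leq1$.

The term $N[u]$ has no sign, but a suitable average of it does. Let
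\[
\cP h(r)=\frac3{4r^{3/2}}\int_0^r(r-\omega)\,h(\omega)\frac{\dd\omega}{\sqrt\omega}.
\]
This operator commutes with $\cL$, since both are multiplicative convolutions.

\begin{lm}\label{lm:KPP}
If $\omega f$ is bounded, and $\varphi$ is continuous with compact support in $[0,\infty)$, then
\begin{equation}\label{regroup}
\int\varphi\sqrt\omega\,Q[f]\,\dd\omega=\iiint_{\{x<y<z\}}\cK_\varphi\sqrt{xyz}\,f(x)f(y)f(z)\,\dd x\dd y\dd z.
\end{equation}
Moreover, $\cP N[u]\geq0$ whenever $0\leq u\leq1$.
\end{lm}
\begin{proof}
By Lemma \ref{lm:K} the gain and loss terms converge absolutely, so we may collect the contributions of each triple $x<y<z$. The gain term yields $\sqrt x\,\varphi(z+y-x)+\sqrt x\,\varphi(z-y+x)+\sqrt w\,\varphi(w)$. The loss term yields $(2\sqrt x-\sqrt w)\varphi(z)+\sqrt w\,\varphi(y)+\sqrt w\,\varphi(x)$. This is \eqref{regroup}.

Now take $\varphi=(r-\omega)_+$, and apply the same regrouping to $N[u]$. Then $\cK_\varphi\geq0$ is integrated against a positive weight times $u_1u_2+u_1u_3+u_2u_3-u_1u_2u_3\geq0$.
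\end{proof}

\subsection{Invariance of $\cM$}
\begin{lm}\label{lm:right}
If $F$ and $G$ are nonnegative and nonincreasing, then $\kappa_p[F,G](x,z)\geq0$ for $z>x$. In particular, if $\theta\leq\tilde\theta$ are elements of $\cM$ that agree on $(0,x]$, then $\cQ[\theta](x)\leq\cQ[\tilde\theta](x)$.
\end{lm}
\begin{proof}
We have
\[
\int_p^xF(y)\big(G(y+d)+G(x+z-y)\big)\dd y\geq F(x)I[G],
\]
and likewise with $F$ and $G$ exchanged. These two inequalities use disjoint parts of the positive terms in \eqref{kappa}. The second claim follows by integrating along the segment from $\theta$ to $\tilde\theta$.
\end{proof}

\begin{pr}\label{pr:invariance}
If $\theta\in\cM$, then $\cQ[\theta]+\Lambda_*\theta\in(c_0+\Lambda_*)\cM$.
\end{pr}
\begin{proof}
The function is nonnegative and right-continuous. By dominated convergence its limit at zero is $c_0\theta(0^+)^3+\Lambda_*\theta(0^+)$. So we only need to prove that it is nonincreasing.

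Write $\theta=\int\one_{(0,a)}\dd\pi(a)$, with a measure $\pi$ on $(0,\infty]$ of mass at most one. Let $B_{abc}(x)$ be the symmetric trilinear form of $\cQ$, evaluated at $\one_{(0,a)}$, $\one_{(0,b)}$ and $\one_{(0,c)}$. It is continuous in $x$, except for an upward jump of size at most $\frac13\Lambda_*$ at each of $a,b,c$. After integration against $\pi^{\otimes3}$, these jumps are compensated by $\Lambda_*\theta$. It thus suffices to show that $B_{abc}'\leq0$ away from $a,b,c$. We may assume that $a\leq b\leq c<\infty$, as infinite values follow by taking limits.

In this proof let $f=f_*$ and $f_a=f\one_{(0,a)}$. The function $B_{abc}(x)$ is homogeneous of degree zero in $(x,a,b,c)$. So Euler's identity gives $xB_{abc}'(x)=-\frac16\sqrt x\,(S_a+S_b+S_c)$, with
\[
S_a=\kappa[f_b,f_c](x,a),\qquad S_b=\kappa[f_a,f_c](x,b),\qquad S_c=\kappa[f_a,f_b](x,c).
\]
If $x<a$, all three terms are nonnegative by Lemma \ref{lm:right}. If $x>c$, the same holds because the negative terms in \eqref{kappa} vanish. In the two remaining cases only $p\in(0,a)$ contributes. An integral whose upper limit is below its lower limit is understood to be zero.

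{\em The case $a<x<b$.} Let $e=b-x$ and $e'=c-x$. We compare $\kappa_p[f_b,f_c](x,a)$ with $\kappa_p[f,f](x,a)$. In the first integral of \eqref{kappa}, each of the two products is cut off at some $y\geq a+e$, which costs at most $1/(a+e)$. Including the changes in the other terms, we get
\begin{multline*}
\kappa_p[f_b,f_c](x,a)\geq\kappa_p[f,f](x,a)-\frac2{a+e}\\
-\sum_{\eta\in\{e,e'\}}\int_p^{a-\eta}\big(f(y)-f(x)\big)f(x+a-y)\dd y.
\end{multline*}
Discarding some positive terms, we also have
\begin{align*}
\kappa_p[f_a,f_c](x,b)&\geq\int_p^af(y)f(y+e)\dd y+\int_p^{a-e}\big(f(y)-f(x)\big)f(y+e)\dd y,\\
\kappa_p[f_a,f_b](x,c)&\geq\int_p^{a-e'}\big(f(y)-f(x)\big)f(y+e')\dd y.
\end{align*}
On $(p,a-\eta)$ we have $f(y)\geq f(x)$ and $f(y+\eta)\geq f(x+a-y)$. So the terms with $f(y)-f(x)$ have a nonnegative sum. Integrating with respect to $\dd\sqrt p$ and using \eqref{kstar}, we obtain
\[
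S_a+S_b+S_c\geq\int_0^a\frac{\dd y}{\sqrt y\,(y+e)}-\frac{2\sqrt a}{a+e}\geq0.
\]

{\em The case $b<x<c$.} Now let $e=c-x$. By convexity of $f$,
\begin{align*}
\kappa_p[f_b,f_c](x,a)&\geq\int_p^bf(y)\big[f_c(x+y-a)+f_c(x+a-y)-2f(x)\big]\dd y\\
&\geq-\int_p^bf(y)f(x+|y-a|)\one_{\{|y-a|>e\}}\dd y.
\end{align*}
The same bound holds with $a$ and $b$ exchanged. Let $a'=a\wedge(b-e)$. Since $f(x+|\cdot|)\leq1/b$, integration with respect to $\dd\sqrt p$ gives
\[
S_a\geq-\frac1b\int_0^{a-e}\frac{\dd y}{\sqrt y}-\sqrt a\int_{a+e}^b\frac{\dd y}{y^2},\qquad S_b\geq-\frac1b\int_0^{a'}\frac{\dd y}{\sqrt y}.
\]
The first integral in \eqref{kappa} gives
\[
S_c\geq\int_0^{a-e}\frac{\dd y}{\sqrt y\,(y+e)}+\int_0^{a'}\frac{\dd y}{\sqrt y\,(y+e)},
\]
where $y+e\leq b$ in both integrals. This settles the case $a+e\geq b$. If $a+e<b$, then $a'=a$. The integrals up to $a'$ then leave at least $2\sqrt a\,(\frac1{a+e}-\frac1b)$, which is twice the remaining negative term.
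\end{proof}

Writing \eqref{theta} as
\[
\partial_\tau\theta=(\cQ[\theta]+\Lambda_*\theta)-(c_0+\Lambda_*)\theta,
\]
we see from Proposition \ref{pr:invariance} that the Picard iterates for the Duhamel formula stay in $\cM$. So \eqref{theta} defines a global semiflow on $\cM$. By \eqref{bounds}, any two trajectories satisfy
\begin{equation}\label{local}
|\theta(\tau)-\tilde\theta(\tau)|\leq e^{\tau K}|\theta(0)-\tilde\theta(0)|.
\end{equation}
By dominated convergence, the value $n(\tau)=\theta(\tau,0^+)=\sup\theta(\tau)$ solves
\begin{equation}\label{ode}
\dot n=c_0(n^3-n).
\end{equation}

\begin{proof}[Proof of Theorem \ref{tm:time}]
By \eqref{ode} we have $n\equiv1$, so the claims on $f$ follow from \eqref{change}.

If the mass is finite, then $\theta_0\leq C\omega^{-1/3}$ by monotonicity. This bound propagates for finite $\tau$, by \eqref{local} with $\tilde\theta=0$. Thus \eqref{growth} holds with $\rho=\frac56$, and \eqref{regroup} yields \eqref{weak}. Conservation of mass follows from Lemma \ref{lm:upper} below, whose proof uses only Definition \ref{df:weak}.
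\end{proof}

\section{Propagation of fronts}\label{sec:fronts}
In this section $\theta$ is a trajectory of \eqref{theta} in $\cM$, and $u=1-\theta$. We first bound the speed from above.

\begin{lm}\label{lm:ahead}
If $0<\lambda<1$ and $u(0,\omega)\leq C\omega^\lambda$, then $u(\tau,\omega)\leq C'e^{\sigma(\lambda)\tau}\omega^\lambda$.
\end{lm}
\begin{proof}
By \eqref{ueq} and Lemma \ref{lm:KPP} we have $\cP u(\tau)\leq e^{\tau\cL}\cP u(0)$. Since $u$ is nondecreasing in $\omega$, we also have $u(\tau,\omega)\leq C\,\cP u(\tau,2\omega)$.
\end{proof}

\begin{df}
We say that $\theta$ {\em recedes at speed $v$} if for every $\eta>0$ there are $Y_0$ and $\tau_0$ such that $\theta(\tau,\omega)\leq\eta$ whenever $\tau\geq\tau_0$ and $\omega e^{v\tau}\geq Y_0$.
\end{df}
This property passes from $v$ to all smaller speeds.

\begin{pr}\label{pr:spread}
If $\theta(0)\not\equiv1$, then $\theta$ recedes at every speed $v\in(0,v_*)$.
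\end{pr}
\begin{proof}
We use the variable $x=\log\omega$, in which $\cL u(x)=\int J(z)u(x+z)\dd z-\Lambda_1u(x)$, with $J>0$ and $\Lambda_1=\Lambda_*+c_0$. Let $J_Ru(x)=\int_{-R}^RJ(z)u(x+z)\dd z$, and
\[
\sigma_R(\zeta)=\int_{-R}^RJ(z)e^{\zeta z}\dd z-\Lambda_1,\qquad v_R=\inf_{\lambda>0}\frac{\sigma_R(\lambda)}\lambda.
\]
By monotone convergence we can fix $R$ such that $\sigma_R(0)>0$ and $v_R>v$. The infimum is then attained at some $\lambda_R>0$.

{\em Step 1.} Let $\delta=\hat K(0)^{-1}\int_R^\infty J$. We claim that
\begin{equation}\label{coop}
\partial_\tau u\geq J_R(u\wedge\delta)-\Lambda_1u\quad\text{wherever }u\leq\delta.
\end{equation}
At such a point $x$, let $h=u(x+R)\wedge\delta$ and $\tilde u=u\wedge h$. Then $\tilde u=u$ on $(-\infty,x]$, so Lemma \ref{lm:right} gives
\[
\partial_\tau u(x)\geq\cL\tilde u(x)-N[\tilde u](x)\geq J_R(u\wedge\delta)(x)+h\int_R^\infty J-\Lambda_1u(x)-\hat K(0)h^2.
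\]
Since $h\leq\delta$, this proves \eqref{coop}.

{\em Step 2.} The entire function $\sigma_R(\zeta)-v_R\zeta$ has a double zero at $\lambda_R$. Take $v'\in(v,v_R)$ close to $v_R$. By Rouch\'e's theorem, $\sigma_R(\zeta)-v'\zeta$ has two zeros near $\lambda_R$, and they cannot be real. We write them as $\alpha\pm i\beta$, with $0<\beta<\pi/R$.

Let $W(y)=e^{\alpha y}\sin\beta y$ on $[0,\pi/\beta]$, and $W=0$ elsewhere. The function $e^{\alpha y}\sin\beta y$ solves the linear equation exactly, and it lies below $W$ within distance $R$ of that interval. Hence $v'W'\leq J_RW-\Lambda_1W$ almost everywhere.

Choose $x_0$ large and $\epsilon>0$ small, so that $\underline u=\epsilon W(x+v'\tau-x_0)$ satisfies $\underline u\leq\delta$ and $\underline u(0)\leq u(0)$. Where $\underline u>u$, \eqref{coop} gives $\partial_\tau(\underline u-u)\leq C\sup(\underline u-u)_+$. So $\underline u\leq u$ by Gronwall's lemma. By monotonicity there are then $\delta'>0$ and $x_1$ such that $\theta\leq1-\delta'$ for $x\geq x_1-v'\tau$.

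{\em Step 3.} Given $\eta>0$, let $S$ be a time at which the solution to \eqref{ode} with $n(0)=1-\delta'$ is below $\eta/2$. We compare $\theta(\tau+\cdot)$ with the trajectory that starts from $\theta(\tau)\wedge(1-\delta')$. By \eqref{local},
\[
\theta(\tau+S)\leq\tfrac\eta2+e^{SK}\one_{(-\infty,x_1-v'\tau)}.
\]
The right hand side is at most $\eta$ for $x\geq x_2-v'\tau$, with $x_2$ independent of $\tau$. So $\theta$ recedes at speed $v'>v$.
\end{proof}

Behind the front the spectrum freezes.

\begin{lm}\label{lm:behind}
Suppose that $\theta$ recedes at a speed $v>3c_0$. Let $\epsilon=c_0/(2v)$, and set
\[
\xi=(\omega\wedge1)e^{v\tau},\qquad w(\tau,\omega)=\xi^{2\epsilon}\theta(\tau,\omega)=(\omega\wedge1)^{c_0/v}\,\omega f(t,\omega).
\]
Then $w$ is bounded, the limit $w(\infty,\omega)$ exists, and for $\xi\geq1$ we have
\[
|w(\infty,\omega)-w(\tau,\omega)|\leq C\xi^{-\epsilon},\qquad w(\infty,\omega)\geq C^{-1}w(\tau,\omega).
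\]
\end{lm}
\begin{proof}
Let $\eta>0$ be small, take the corresponding $Y_0$ and $\tau_0$, and set $Y=Y_0\eta^{-1/\epsilon}$. For $\tau\geq\tau_0$ we consider the barrier
\[
b(\tau,\omega)=\eta\left(\frac{(\omega\wedge Ye^{-v\tau_0})\,e^{v\tau}}Y\right)^{-\epsilon}.
\]
It satisfies $\partial_\tau b=-\frac12c_0b$ and $b(\tau_0)\geq\eta$. Since $3\epsilon<\frac12$, we also have $K(b^3)\leq C_1b^3$ with $C_1$ independent of $\eta$.

Where $b\geq\eta$ we have $\theta\leq b$, because there either $\theta\leq\eta$, or $\omega e^{v\tau}\leq Y_0$ and $b\geq1$. Let $Z(\tau)=\sup_\omega\theta/b$, which is continuous. Where $b\leq\eta$, \eqref{bounds} gives
\[
\partial_\tau(\theta/b)\leq-\tfrac12c_0\,\theta/b+C_1\eta^2Z^3.
\]
If $16C_1\eta^2\leq c_0$, then a bound $Z\leq2$ on $[\tau_0,\tau]$ improves to $Z\leq1$. So $Z\leq1$ for all $\tau\geq\tau_0$, and hence $\theta\leq C\xi^{-\epsilon}$ for all $\tau\geq0$.

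Now $\partial_\tau w=\xi^{2\epsilon}\omega\Gamma[\theta f_*]-\Lambda[\theta f_*]w$. By \eqref{bounds}, the first term lies in $[0,C\xi^{-\epsilon}]$, and $0\leq\Lambda[\theta f_*]\leq C\xi^{-2\epsilon}$. Since $w\leq1$ as long as $\xi\leq1$, integration in $\tau$ proves all claims.
\end{proof}

\section{Existence of self-similar profiles - Theorem \ref{tm:profiles}}\label{sec:profiles}
Let $v=c_0/(\nu-1)$ and $\Theta=\xi\Phi$. Then \eqref{profile} becomes
\begin{equation}\label{wave}
v\,\xi\Theta'=\cQ[\Theta]-c_0\Theta,
\end{equation}
which says that $\Theta(\omega e^{v\tau})$ solves \eqref{theta}. Under \eqref{change} we have $\ell(t)=e^{-v\tau}$, so this solution is the one in \eqref{ansatz}. The condition $\nu\leq\nu_*$ is equivalent to $v\geq v_*$.

We give $\cM$ the topology of $L^1_{\rm loc}(0,\infty)$, in which it is compact by Helly's theorem. We write $S_v(\tau)\theta(0)=\theta(\tau,e^{-v\tau}\cdot)$ for the semiflow in the moving frame. It is jointly continuous, by \eqref{local} and since $\partial_\tau\theta$ is bounded. Its stationary points are Lipschitz in $\log\xi$, hence they are $C^1$ solutions to \eqref{wave}. Lastly, let $U(\tau)h=(e^{\tau\cL}h)(e^{-v\tau}\cdot)$, so that
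\begin{equation}\label{U}
U(\tau)\xi^\mu=e^{(\sigma(\mu)-\mu v)\tau}\xi^\mu.
\end{equation}

\begin{proof}[Proof of Theorem \ref{tm:profiles}]
{\em Necessity and asymptotics.} Let $\Theta\in\cM$ be a nonconstant solution to \eqref{wave}. Its limits at $0$ and $\infty$ are zeros of $n^3-n$, so they are $1$ and $0$. Thus $\Theta(\omega e^{v\tau})$ recedes at speed $v$, and at no larger speed. Proposition \ref{pr:spread} now implies that $v\geq v_*$.

Since $v\xi\Theta'\geq-(\Lambda_*+c_0)\Theta$, we have $\Theta>0$. Lemma \ref{lm:behind} with $\omega=1$ then shows that $\xi^{\nu-1}\Theta(\xi)$ has a positive limit as $\xi\to\infty$. In particular Remark \ref{rk:same} applies.

{\em Existence for $v>v_*$.} Take $\lambda<\lambda_*$ with $\sigma(\lambda)=\lambda v$, and let $\mu=(2\lambda)\wedge\lambda_*$. Then $\delta=\mu v-\sigma(\mu)$ is positive. Consider the compact convex set
\[
\mathcal Y=\big\{\theta\in\cM\,:\,\xi^\lambda-B\xi^\mu\leq\cP(1-\theta)\leq\xi^\lambda\big\}.
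\]
For large $B$ it contains $(1-c\xi^\lambda)_+$, where $c$ is such that $\cP(c\xi^\lambda)=\xi^\lambda$.

The upper bound is preserved by $S_v$, by Lemma \ref{lm:KPP} and \eqref{U}. It implies that $u\leq1\wedge C\xi^\lambda$, so $\cP N[u]\leq C_2\xi^\mu$ with $C_2$ independent of $B$. Duhamel's formula in the moving frame then gives
\[
\cP u(\tau)\geq\xi^\lambda-Be^{-\delta\tau}\xi^\mu-\tfrac{C_2}\delta(1-e^{-\delta\tau})\xi^\mu.
\]
So $\mathcal Y$ is invariant if $B\geq C_2/\delta$.

By Schauder's theorem each $S_v(2^{-j})$ has a fixed point in $\mathcal Y$, and any accumulation point of these is stationary. This argument is standard, cf.~\cite{EMR05}, \cite{KV16}. Since $\mathcal Y$ contains no constants, we have found a profile.

{\em Existence for $v=v_*$.} Take profiles $\Theta_j$ with speeds $v_j\downarrow v_*$, dilated so that $\Theta_j(1)=\frac12$. They are uniformly Lipschitz in $\log\xi$. A locally uniform limit solves \eqref{wave} with $v=v_*$. It is nonconstant, since $\frac12$ is not a zero of $n^3-n$.
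\end{proof}

\section{Growth of the condensate - Theorem \ref{tm:infinite}}\label{sec:condensate}
In this section $g$ is any weak solution. We set
\[
\varphi_r(\omega)=(1-\omega/r)_+^3,\qquad P(t,r)=\int\varphi_r\,\dd g(t).
\]
Then $\frac18m(t,\frac r2)\leq P(t,r)\leq m(t,r)$. The function $P$ is nondecreasing in $r$, and also in $t$ since $\varphi_r$ is convex. Hence $M(t)=P(t,0^+)$ is nondecreasing.

\begin{lm}\label{lm:upper}
Suppose that \eqref{growth} holds, and that $P(0,r)\leq Z_0r^{1-\rho}$ for all $r\geq L>0$. Then $P(t,L)\leq2Z_0L^{1-\rho}$ for $t\leq c_\rho Z_0^{-2}L^{2\rho-1}$. If $\rho>\frac23$, then the mass of $g$ is constant.
\end{lm}
\begin{proof}
For $x\leq y\leq z$ we claim that
\[
\cK_{\varphi_r}(x,y,z)\leq\frac C{z+r}\sqrt{\frac r{x+r}}.
\]
If $z\leq4r$, then both terms of $\cK_{\varphi_r}$ are at most $\|\varphi_r''\|_\infty y^2/\sqrt{yz}\leq C/r$. If $z>4r$, then the first term vanishes unless $x<r$ and $y>z-r$. The second vanishes unless $0<w<r$, in which case $w\leq x$ and $y\geq z/2$. This proves the claim.

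Let $Z(t)=\sup_{r\geq L}r^{\rho-1}P(t,r)$, which is nondecreasing and finite. A dyadic decomposition, which converges since $\rho>\frac12$, gives
\[
\partial_tP(t,r)\leq C\int\sqrt{\frac r{x+r}}\,\dd g(x)\int\frac{m(t,z)}{z+r}\,\dd g(z)\leq CZ(t)^3r^{2-3\rho}\quad\text{for }r\geq L.
\]
So $Z$ is locally Lipschitz with $\dot Z\leq CL^{1-2\rho}Z^3$, and the first statement follows. For the second we let $r\to\infty$ in the last display.
\end{proof}

\begin{lm}\label{lm:lower}
Let $p,r_0,t>0$ and $H\geq2$. Suppose that $P(0,r)\geq p\,(r/r_0)^2$ for all $r\leq r_0$, and that $P(t,r_0)\leq Hp$. Then for every $\delta\in(0,\frac12)$,
\[
M(t)\geq P(0,r_0)-C_\delta\sqrt{r_0H^\delta/t}.
\]
\end{lm}
\begin{proof}
Let $r'\leq r\leq r_0$, and write $G_r(s)=g(s,(r,2r])$. Split $(r,2r]$ into at most $5r/r'$ intervals of length at most $r'/4$. If $x\leq r'/4$, and $y,z$ lie in the same interval, then $\cK_{\varphi_{r'}}\geq\frac1{16r}$. By the Cauchy-Schwarz inequality,
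\begin{equation}\label{prod}
\partial_sP(s,r')\geq c\,\frac{r'}{r^2}\,P(s,\tfrac{r'}4)\,G_r(s)^2.
\end{equation}
Let $B=2+2/\delta$, $h=H(r_0/r)^2$ and $r_j=4^{-j}r$ for $j\geq1$, and read $r_j=r$ for $j=0$. For $s\leq t$ and $j\geq0$ we have
\[
P(s,r)\leq16^jh\,P(0,r_j).
\]
Let $j=j(s)\geq0$ be the first index for which $P(s,r_{j+1})\geq4^{-B}P(s,r_j)$. Up to that index $P(s,r_j)\leq4^{-Bj}P(s,r)$, so $j(s)$ exists and $4^{j(s)}\leq h^{\delta/2}$.

For this index, \eqref{prod} gives $G_r(s)^2\leq C_\delta\,r\,4^j\,\partial_s\log P(s,r_j)$. We sum over all $j$ with $4^j\leq h^{\delta/2}$ and integrate, to find
\[
\int_0^tG_r^2\,\dd s\leq C_\delta\,r\sum_j4^j\log(16^jh)\leq C_\delta\,r\,h^\delta.
\]
Summing over $r=2^{-i}r_0$, $i\geq1$, we obtain $\int_0^tg(s,(0,r_0])\dd s\leq C_\delta\sqrt{t\,r_0H^\delta}$. The claim follows, since $M(t)+g(s,(0,r_0])\geq P(0,r_0)$ for all $s\leq t$.
\end{proof}

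\begin{pr}\label{pr:short}
Let $g$ be a weak solution with bounded mass, let $\rho\in(\frac12,1)$, and let $\alpha=\frac{1-\rho}{2\rho-1}$. If $m(0,r)\asymp r^{1-\rho}$ as $r\to0$, then $M(t)\asymp t^\alpha$ as $t\to0$. If only $m(0,r)=r^{1-\rho+o(1)}$, then $M(t)=t^{\alpha+o(1)}$.
\end{pr}
\begin{proof}[Proof of Proposition \ref{pr:short} and Theorem \ref{tm:infinite}]
We treat the first statement and the theorem together. Let $L=(Ct)^{1/(2\rho-1)}$ with $C$ large. Lemma \ref{lm:upper} gives $M(t)\leq P(t,L)\leq C'L^{1-\rho}$.

Next let $r_0=\eta L$, with $\eta\in(0,1)$ fixed below. For small, respectively large, $t$, Lemma \ref{lm:lower} applies with $p=cr_0^{1-\rho}$ and $H=C/\eta$, where $c$ and $C$ do not depend on $\eta$. Since $L/t\asymp L^{2-2\rho}$, it gives
\[
M(t)\geq L^{1-\rho}\big(c\,\eta^{1-\rho}-C_\delta\,\eta^{(1-\delta)/2}\big).
\]
The bracket is positive if $\delta<2\rho-1$ and $\eta$ is small.

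For the second statement, the upper bound follows from Lemma \ref{lm:upper} with any exponent in $(\rho,1)$. For the lower bound we take $p=cr_0^2$ and $H=Cr_0^{-2}$, which gives
\[
M(t)\geq r_0^{1-\rho+o(1)}-C_\delta\,r_0^{1/2-\delta}t^{-1/2}.
\]
Given $\eta>0$, let $r_0=t^{\eta+1/(2\rho-1)}$. If $\delta$ is small in terms of $\eta$, then the first term dominates as $t\to0$. As $\eta$ was arbitrary, the proof is complete.
\end{proof}

\section{Asymptotics near blow-up - Theorems \ref{tm:selection}, \ref{tm:convergence} and \ref{tm:bounded}}\label{sec:asymptotics}
\begin{proof}[Proof of Theorem \ref{tm:selection}]
Let $v\in(3c_0,v_*)$. By Proposition \ref{pr:spread} and Lemma \ref{lm:behind}, the limit $f(t_*,\omega)$ exists, and
\begin{equation}\label{dom}
\omega f(t,\omega)\leq C_v(\omega\wedge1)^{-c_0/v}\quad\text{for all }t\leq t_*.
\end{equation}

For the lower bound, Lemma \ref{lm:ahead} gives $u\leq C(\omega e^{v_*\tau})^{\lambda_*}$. So there is $c\in(0,1)$ such that $\theta\geq\frac12$ when $\omega e^{v_*\tau}\leq c$. For small $\omega$, define $\tau_1<\tau_2$ by $\omega e^{v_*\tau_1}=c$ and $\omega e^{v\tau_2}=1$.

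At time $\tau_1$ we have $\omega f=e^{c_0\tau_1}\theta\geq C^{-1}\omega^{-c_0/v_*}$. Since $\partial_\tau\log f\geq-\Lambda_*$, at most a factor $e^{\Lambda_*(\tau_2-\tau_1)}$ is lost until time $\tau_2$. By Lemma \ref{lm:behind}, only a constant factor is lost afterwards. Hence
\[
\omega f(t_*,\omega)\geq C_v^{-1}\,\omega^{-c_0/v_*+\Lambda_*(1/v-1/v_*)}.
\]
Letting $v\uparrow v_*$ in this bound and in \eqref{dom}, we obtain $f(t_*,\omega)=\omega^{-\nu_*+o(1)}$.

By \eqref{dom} and dominated convergence, any continuation equals $\sqrt\omega f(t_*,\cdot)$ at time $t_*$. Thus $M(t_*)=0$, and $m(t_*,r)=r^{1-\rho+o(1)}$ with $\rho=\nu_*-\frac12$. We conclude by Proposition \ref{pr:short}, since $\frac{1-\rho}{2\rho-1}=\gamma(\nu_*)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tm:convergence}]
We choose $\lambda_0<\frac14\wedge\lambda_*$ so small that $v=\sigma(\lambda)/\lambda$ exceeds $2\hat K(\frac12)$ for all $\lambda<\lambda_0$. Since $\sigma$ is convex and $\sigma(\frac12)\leq\hat K(\frac12)$, we then have
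\begin{equation}\label{gap}
\sigma(\mu)<\mu v\quad\text{for all }\mu\in(\lambda,\tfrac12].
\end{equation}
We work in the moving frame $\xi=\omega e^{v\tau}$. There $u\leq1\wedge C\xi^\lambda$ by Lemma \ref{lm:ahead}, so $|N[u]|\leq C\xi^{2\lambda}$.

For every $\eta>0$ we have $|u(0)-c\xi^\lambda|\leq\eta\xi^\lambda+C_\eta\xi^{1/2}$. Hence $U(\tau)u(0)\to c\xi^\lambda$ locally uniformly, by \eqref{U} and \eqref{gap}. By compactness, every sequence $\tau_j\to\infty$ has a subsequence along which $\theta(\tau_j+\cdot)$ converges to a trajectory of $S_v$ in $\cM$ that is defined for all $\tau\in\mathbb R$. Passing to the limit in Duhamel's formula, we find that its deficit satisfies
\begin{equation}\label{entire}
u\leq C\xi^\lambda,\qquad u(\tau)=c\xi^\lambda-\int_{-\infty}^\tau U(\tau-\tau')N[u(\tau')]\,\dd\tau'.
\end{equation}

We claim that there is only one such trajectory. Let $u$ and $\tilde u$ be two of them. Suppose that $|u-\tilde u|\leq C\xi^\mu$ for all $\tau$ and some $\mu\in[\lambda,\frac12)$, as is the case for $\mu=\lambda$. Let $\mu'=(\mu+\lambda)\wedge\frac12$. Since $u,\tilde u\leq C\xi^{\mu'-\mu}$, the formula for $N$ and Young's inequality give $|N[u]-N[\tilde u]|\leq C\xi^{\mu'}$. So $|u-\tilde u|\leq C\xi^{\mu'}$, by \eqref{entire} and \eqref{gap}.

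After finitely many steps we reach $|u-\tilde u|\leq C\xi^{1/2}$ for all $\tau$. Then \eqref{local} yields
\[
|u(\tau)-\tilde u(\tau)|\leq Ce^{(\hat K(1/2)-v/2)(\tau-\tau')}\xi^{1/2}\to0\quad\text{as }\tau'\to-\infty,
\]
which proves the claim.

As \eqref{entire} is invariant under time shifts, this trajectory is stationary. It is therefore a solution $\Theta$ to \eqref{wave} that depends only on $\lambda$ and $c$, and $1-\Theta=c\xi^\lambda+O(\xi^{2\lambda})$. It follows that $S_v(\tau)\theta_0\to\Theta$. The convergence is uniform, since the functions are monotone with values in $[0,1]$, and $\Theta$ is continuous with limits $1$ and $0$. This is the first assertion, with $\Phi=\Theta/\xi$.

In particular $\theta$ recedes at speed $v$, and Lemma \ref{lm:behind} shows for every $\xi\geq1$ that
\[
\limsup_{\omega\to0}\big|\omega^\nu f(t_*,\omega)-\xi^{\nu-1}\Theta(\xi)\big|\leq C\xi^{-(\nu-1)/2}.
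\]
Letting $\xi\to\infty$ gives $f(t_*,\omega)\sim A\omega^{-\nu}$. The statement on $M$ follows from Proposition \ref{pr:short}, as in the previous proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tm:bounded}]
Let $\chi=\omega/(\omega+\varepsilon)$, so that $\cQ[\chi]=c_0\chi$ by Lemma \ref{lm:RJ}. Let $\theta$ be the trajectory starting from $\theta_0$. The function $\chi\theta$ solves \eqref{theta} up to the error $E=\cQ[\chi\theta]-\chi\cQ[\theta]$. Comparing once with $\theta\equiv1$ and once with $\chi\equiv1$, we get from \eqref{bounds} and Lemma \ref{lm:ahead} that
\[
|E|\leq2Ku\leq Ce^{C\tau}\omega^{\lambda_*},\qquad|E|\leq K(1-\chi)+C(1-\chi)\leq C(\varepsilon/\omega)^{1/4}.
\]
So $E\to0$ uniformly for bounded $\tau$. Now \eqref{theta} is an ordinary differential equation in a Banach space, with a locally Lipschitz right hand side. Hence, for any $t_1<t_*$, the solution $f^\varepsilon$ exists on $[0,t_1]$ for small $\varepsilon$, and $\omega(f^\varepsilon-\chi f)\to0$ uniformly there.

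As in the proof of Theorem \ref{tm:time}, $\sqrt\omega f^\varepsilon$ is a weak solution with constant mass, and it has no condensate while $f^\varepsilon$ exists. It remains to show, for $t>0$ and small $\varepsilon$, that any weak solution with bounded mass that extends it up to time $t_*+t$ has $M(t_*+t)>0$.

Let $\eta=\frac12(\nu_*-1)$. By Theorem \ref{tm:selection}, for every small $r_0$ there is $t_1<t_*$ such that $P^\varepsilon(t_1,r_0)\geq r_0^{1/2-\eta}$ for all small $\varepsilon$. Moreover $P^\varepsilon(t_1,r)\geq P^\varepsilon(0,r)\geq cr^2$ for $r\leq r_0$, and the masses are bounded, both uniformly in $\varepsilon\leq1$. We apply Lemma \ref{lm:lower} from time $t_1$, with $p=cr_0^2$ and $H=Cr_0^{-2}$, to get
\[
M(t_*+t)\geq r_0^{1/2-\eta}-C_\delta\,r_0^{1/2-\delta}t^{-1/2}.
\]
This is positive if $\delta<\eta$ and $r_0$ is small.
\end{proof}

\end{document}
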